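# Hodge theory for tropical cycles on affine manifolds with singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a closed polarized affine manifold with singularities in the sense of Gross and Siebert, not necessarily integral. If the singularities are symple, we prove in all degrees that the affine cohomology of $B$ satisfies Poincaré duality, the hard Lefschetz theorems for the polarization and for the radiance obstruction, and the Hodge–Riemann relations. For arbitrary positive singularities we prove a Bochner theorem: every real cohomology class of $B$ contains a unique parallel form. If $B$ is simply connected, it follows that its holonomy is Zariski dense in a product of special linear and symplectic groups, and that $B$ has the real cohomology ring of a product of spheres and complex projective spaces. The proofs use no Calabi–Yau variety, and in general there is none.

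## Introduction

Ruddat [Ru] introduced the homology of tropical cycles on an affine manifold with singularities. He proved that it is dual to cohomology in bidegree $(1,1)$ when the singularities are symple. These groups are meant to be the Hodge groups of a Calabi–Yau manifold, so one asks much more of them than duality. We show that they carry the Lefschetz structure and the positivity that Hodge theory predicts, for reasons of affine and convex geometry alone.

### 0.1. A dodecahedron as a leading example

Let $B$ be the boundary of a convex polytope in $\mathbb R^3$ with $k$ edges and with the origin in its interior. Take the facets as charts, and at a vertex $v$ take the projection to $\mathbb R^3/\mathbb Rv$. This gives an affine structure away from a set $\Delta$ with one point on each edge. Let $\iota\colon B\setminus\Delta\to B$ be the inclusion and $\check\Lambda$ the local system of parallel real covectors. Then $H^1(B,\iota_*\check\Lambda)$ has dimension $k-4$ and carries a symmetric cup product.

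On the base of an elliptic K3 surface with 24 nodal fibers, the corresponding form has signature $(2,18)$ by the Hodge theory of the surface. The dodecahedron has 30 singular points, so it is the base of no such fibration. Nevertheless its form has signature $(2,24)$, and in general the signature is $(2,k-6)$. This is an instance of our main theorem.

### 0.2. Two Lefschetz operators

We work with the *polarized tropical manifolds* of Gross and Siebert, recalled in §1. They are closed, and we replace integrality by the existence of a parallel density. Coefficients are real throughout. Put $n=\dim B$ and
$$H^{p,q}=H^q\big(B,\iota_*\textstyle\bigwedge^p\check\Lambda\big),\qquad h^{p,q}=\dim H^{p,q}.$$
This bigraded algebra has a trace $\int\colon H^{n,n}\to\mathbb R$. Multiplication by the class of the polarization and contraction with the radiance obstruction give commuting operators
$$L\colon H^{p,q}\to H^{p+1,q+1},\qquad N\colon H^{p,q}\to H^{p-1,q+1}.$$
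Signs are fixed in §3 and §5. Mirror symmetry exchanges the two classes [GS06, Proposition 1.50].

**Theorem 1.** *Let $B$ be a polarized symple tropical manifold.*

1. *The pairing $H^{p,q}\otimes H^{n-p,n-q}\to\mathbb R$ is perfect.*
2. *The maps $L^{n-p-q}\colon H^{p,q}\to H^{n-q,n-p}$ for $p+q\le n$ and $N^{p-q}\colon H^{p,q}\to H^{q,p}$ for $p\ge q$ are isomorphisms.*
3. *Let $p+q\le n$ and $p\ge q$. If $0\ne\alpha\in H^{p,q}$ is killed by $L^{n-p-q+1}$ and by $N^{p-q+1}$, then*
$$(-1)^{(p+q)(p+q-1)/2}\int\alpha\cdot L^{n-p-q}N^{p-q}\alpha>0.$$

For oriented $B$, Poincaré–Lefschetz duality identifies the real homology of tropical $p,q$-cycles with $H^{n-p,n-q}$, and their intersection product with the cup product [Ru, §4]. So Theorem 1 is also a statement about intersection numbers of tropical cycles.

**Corollary 2.** *Let $B$ be as in Theorem 1.*

1. *We have $h^{p,q}=h^{q,p}=h^{n-p,n-q}$. Moreover $h^{p,q}\le h^{p+1,q+1}$ if $p+q<n$, and $h^{p,q}\le h^{p-1,q+1}$ if $p>q$.*
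2. *For even $n$, the form $\int\alpha\beta$ on $H^{n/2,n/2}$ has signature $\sum_{p,q}(-1)^qh^{p,q}$.*
3. *If $B$ is integral and oriented, Ruddat's pairing of tropical cycles with cohomology is perfect over $\mathbb Q$ in every bidegree.*

### 0.3. The topology and holonomy of the base

Duality fails locally at a conifold point [Ru, §3], so some condition like sympleness is needed above. On the boundary of the Hodge diamond, positivity of the singularities is enough. A *parallel form* is a section of $\bigwedge^\bullet\check\Lambda$ over $B\setminus\Delta$.

**Theorem 3.** *Let $B$ be a polarized positive tropical manifold. Integration over simplices is an isomorphism from the algebra of parallel forms onto $H^\bullet(B,\mathbb R)$.*

This yields an affine counterpart of the holonomy classification behind the Beauville–Bogomolov decomposition.

**Theorem 4.** *Let $B$ be a polarized positive tropical manifold.*

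1. *If $B$ is integral, its linear holonomy representation is semisimple.*
2. *If $B$ is simply connected, this representation is a direct sum $\bigoplus\Lambda_i$, and the Zariski closure of the holonomy group is $\prod G_i$ with $G_i=\mathrm{SL}(\Lambda_i)$ or $G_i=\mathrm{Sp}(\Lambda_i)$. Put $n_i=\dim\Lambda_i$. Then $B$ has the real cohomology ring of the product whose $i$th factor is $S^{n_i}$ or $\mathbb{CP}^{n_i/2}$ respectively.*

Kontsevich and Soibelman [KS] conjectured that the base of a maximal degeneration of simply connected Calabi–Yau manifolds with holonomy $\mathrm{SU}(n)$ is a sphere. For actual degenerations, the rational cohomology of the base is known from the Hodge theory of the fibers [NX, KLSV]. Theorem 4 shows that positivity and a polarization already force this cohomology, whether or not $B$ comes from a degeneration. It says nothing about torsion, so it does not settle the conjecture.

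### 0.4. Toric degenerations and tropical cohomology

Without singularities, the two Lefschetz actions exist on differential forms [Le]. With singularities, Hodge-theoretic facts have so far been imported from other spaces. Under a hypothesis stronger than simplicity, Gross and Siebert identify $H^{p,q}$ with a Hodge group of a smoothing and $N$ with the residue of the Gauss–Manin connection [GS10, GS11]. The equality $h^{1,0}=h^{0,1}$ is obtained this way in [RS, Proposition 4.2]. For Batyrev–Borisov degenerations, Yamamoto [Ya] compares $H^{p,q}$ with the cohomology of a tropical variety. For smooth projective tropical varieties, the analogue of Theorem 1 is due to Amini and Piquerez [AP]. We assume neither a smoothing nor a tropical variety that contracts onto $B$.

Like [AP], we follow the classical route through a Steenbrink complex and the lemma of Saito [Sa] and Guillén–Navarro Aznar [GN]. We obtain this complex from a filtration of the sheaf $\iota_*\bigwedge^\bullet\check\Lambda$ itself, adapted to a handle decomposition of $B$ (§5). Its terms are built from algebras attached to the simplices of a triangulation (§3). They are pure by a local vanishing theorem that extends the one in [Ru] (§2). They satisfy the Hodge–Riemann relations because they are quotients of algebras of simple polytopes of higher dimension (§4). These polytopes are close in spirit to the local models in [GS10] and [Ya].

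Theorem 3 is an affine analogue of Cheeger's theorem on nonnegatively curved polyhedral spaces [Ch]. Its proof (§6) combines Garland's method [Ga] with the bootstrap of Shenfeld and van Handel [SvH], which also appears in [BL].

## 1. Polarized tropical manifolds and their singularities

**Definition 5.** A **tropical manifold** is a closed connected PL $n$-manifold $B$ with a finite decomposition $\mathscr P$ into embedded convex polytopes, glued along faces by affine isomorphisms. For each vertex $v$ we are given an open embedding $\phi_v$ of the open star of $v$ into $\mathbb R^n$ that is affine on each cell. If $v,v'$ are vertices of a cell $\tau$, then $\phi_v$ and $\phi_{v'}$, taken modulo the affine span of the image of $\tau$, must agree on the open star of $\tau$ up to a linear isomorphism.

This is [GS11, Definition 1.2] without the lattice. If the cells and charts are integral, we call $B$ **integral**.

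Let $\mathscr T$ be the barycentric subdivision of $\mathscr P$, with vertices $b_\tau$. We identify a simplex $u\in\mathscr T$ with its vertex set, hence with a chain of cells. Its open star is $U_u$ and its tangent space is $V_u$. For a vertex $w$ of $\mathscr T$, we write $\lambda_w$ for the barycentric coordinate and $uw$ for $u\cup\{w\}$.

The charts $\phi_v|_{U_v}$ and the interiors of the maximal cells form an affine atlas on $B\setminus\Delta$, where $\Delta$ consists of the chains with no cell of dimension $0$ or $n$. *We always assume that this atlas has a parallel density, and we fix one.* This is automatic if $B$ is integral or simply connected. Put
$$\mathcal F^p=\iota_*\textstyle\bigwedge^p\check\Lambda,\qquad \mathcal F=\bigoplus_p\mathcal F^p.$$
The stalk at an interior point of a simplex $r$ is $F(r)=\Gamma(U_r,\mathcal F)$. Vectors in $V_r$ extend to parallel vector fields on $U_r\setminus\Delta$. Deleting the parts of $\Delta$ with trivial monodromy does not change $\mathcal F$.

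A **piecewise linear function** on $U_u$ is a function $f=\sum f(w)\lambda_w$. It is **affine** if it is affine off $\Delta$, that is, if it bends along no $(n-1)$-simplex containing $u$.

Fix a cell $\tau$ with tangent space $V$ and normal space $W$. The cells containing $\tau$ give a complete fan $\Sigma_\tau$ in $W$. After affine changes of coordinates, the charts at the vertices $v$ of $\tau$ take the form
$$\phi_v=(x_v,y)\colon U_{b_\tau}\to V\times W,\qquad x_v|_\tau=\mathrm{id}-b_\tau,$$
with $y$ independent of $v$. Each $x_v$ is unique up to a linear function of $y$. The differences $x_{v'}-x_v$ are functions of $y$ that are linear on the cones of $\Sigma_\tau$.

**Definition 6.**

1. $B$ is **positive** if for every edge $\tau=[v,v']$ we have $x_{v'}-x_v=\psi(y)(v'-v)$ with $\psi$ convex.
2. $B$ is **symple** if for every $\tau$ the charts can be chosen so that
$$x_v=x+\sum_{j=1}^l\psi_j(y)\,m_j(v)\tag{1.1}$$
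with $x$ independent of $v$ and the other terms as follows. There are simplices $\triangle_j\subset V$ and $\check\triangle_j\subset W^*$ of positive dimension. The tangent spaces of the $\triangle_j$ are linearly independent, and so are those of the $\check\triangle_j$. The function $\psi_j=\max\langle\check\triangle_j,\cdot\rangle$ is linear on the cones of $\Sigma_\tau$. The normal fan of $\tau$ refines that of $\triangle_j$, and $m_j(v)$ is the vertex of $\triangle_j$ corresponding to $v$.
3. A **polarization** is a collection of strictly convex piecewise linear functions $\varphi_\tau$ on the fans $\Sigma_\tau$ such that the functions $\varphi_\tau\circ y$ on the sets $U_{b_\tau}$ have affine differences.

Part (1) is the positivity of [GS06, Definition 1.54], and symple implies positive. Part (2) is the polyhedral form of the notion in [Ru, §1]. It includes all positive simple manifolds [GS06, Definition 1.60]. For a face $\omega$ of $\tau$, we write $\triangle_j(\omega)$ for the face of $\triangle_j$ spanned by the $m_j(v)$ with $v\in\omega$. Its tangent space lies in that of $\omega$.

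The differentials of the differences in (3) define the class of the polarization in $H^{1,1}$. The **radiance obstruction** is the class of the cocycle of parallel vector fields $w'-w$ on $U_w\cap U_{w'}$.

**Lemma 7.** *Every function on the vertices of a simplex $u$ extends to an affine function on $U_u$.*

*Proof.* Let $\tau$ be the smallest cell of $u$. The map $y$ is affine on $U_{b_\tau}$. It sends $b_\tau$ to $0$ and the other vertices of $u$ to linearly independent vectors. ∎

We now make the polarization strictly convex on $\mathscr T$. Choose successively $1\gg\delta_n\gg\dots\gg\delta_0>0$, and put
$$\delta_\tau=\delta_{\dim\tau},\qquad \chi=-\sum_\tau\delta_\tau\lambda_{b_\tau},\qquad \Phi_\tau=\varphi_\tau\circ y+\chi+\delta_\tau .$$
The $\Phi_\tau$ are local representatives of a multivalued function $\Phi$. It has the same class as the polarization because $\chi$ is single-valued. All constants implied by $O(\cdot)$ are independent of the $\delta_k$.

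**Lemma 8.** *Let $\tau$ be a cell.*

1. *The function $\chi|_\tau$ is strictly convex on the barycentric subdivision of $\tau$.*
2. *Values $\Phi_\tau(b_\sigma)+O(\delta_\tau)$ at the vectors $y(b_\sigma)$, for $\sigma\supsetneq\tau$, define a strictly convex function on the barycentric subdivision of $\Sigma_\tau$.*
3. *Let $\xi$ be affine on $\tau$ with $\xi\le\chi$ and $\xi(b_\omega)=\chi(b_\omega)$. Then $\xi$ attains its maximum on $\tau$ only at points of $\omega$.*
4. *For each simplex $u$, there is a representative $\Phi_u$ of $\Phi$ on $U_u$ that vanishes on $u$ and is positive on the link of $u$.*

*Proof.* In (1) and (2), a wall is a chain from which one dimension $k$ is missing. Suppose $k<n$. Modulo the smaller cells of the chain, the barycenter of its $(k+1)$-cell is a positive combination of the two barycenters that can fill the gap. So the bend along the wall is a positive multiple of $\delta_{k+1}-O(\delta_k)$. If $k=n$, the bend is that of $\varphi_\tau$ up to $O(\delta_n)$.

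For (3), suppose that a vertex $v\notin\omega$ has $\xi(v)\ge\xi(b_\omega)=-\delta_\omega$. The midpoint $z$ of $v$ and $b_\omega$ is interior to a face $\sigma\supsetneq\omega$. Then $-\delta_\omega\le\xi(z)\le\chi(z)\le-\lambda_{b_\sigma}(z)\delta_\sigma$, which contradicts $\delta_\sigma\gg\delta_\omega$.

For (4), let $\tau$ be the smallest cell of $u$. By (2), there is $\eta\in W^*$ with $\eta(y(b_\sigma))\le\Phi_\tau(b_\sigma)$ for $\sigma\supsetneq\tau$, with equality exactly when $b_\sigma\in u$. Take $\Phi_u=\Phi_\tau-\eta\circ y$. Its value at $b_\omega$ for $\omega\subsetneq\tau$ is $\delta_\tau-\delta_\omega>0$. ∎

## 2. Local cohomology of symple models

**Proposition 9.** *If $B$ is symple and $z\in B$, then $H^q_{\{z\}}(B,\mathcal F)=0$ for $q\ne n$.*

*Proof.* Choose $\tau$ with $z\in U_{b_\tau}$. We embed $U_{b_\tau}$ as an open subset of $V^*\times W$, linearly on simplices. Send $b_\omega$, for $\omega\subset\tau$, into the relative interior of the normal cone of $\omega$, and send $b_\sigma$, for $\sigma\supset\tau$, to $y(b_\sigma)$.

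By (1.1), the tangent local system is glued from trivial ones by the transition maps $1+\sum_jm_j(v)\otimes d\psi_j$. We may translate all $\triangle_j$ and $\check\triangle_j$ so that they contain $0$. By independence, the local system is then the external direct sum of a trivial one and one model for each $j$. Hence $\mathcal F$ is an external tensor product. By the Künneth formula it suffices to treat a single pair $\triangle\subset V$, $\check\triangle\subset W^*$ of full dimensions $a,b\ge1$, with $n=a+b$.

We use induction on $n$. A point of $V^*\times W$ determines faces $\theta\subset\triangle$ and $\check\theta\subset\check\triangle$. Near this point, the model is the product of the model of $(\theta,\check\theta)$ and a trivial factor. So only the origin remains. There the local cohomology is $H_c^q(V^*\times W,\mathcal F)$. It vanishes for $q\le1$, and for $q\ge2$ it equals $H^{q-1}(S,\mathcal F)$, where $S$ is the unit sphere.

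The parallel subspace $W^*\subset\check\Lambda$ defines a filtration of $\mathcal F$. The graded sheaf $\operatorname{gr}\mathcal F$ lies in the constant sheaf $\bigwedge V^*\otimes\bigwedge W^*$. At a point with faces $\theta,\check\theta$, the local monodromy on forms is generated by the operators $1+\check m\wedge i_m$, where $m$ and $\check m$ are edge vectors of $\theta$ and $\check\theta$. So the stalk of $\operatorname{gr}\mathcal F$ is
$$K_\theta\otimes\textstyle\bigwedge W^*+\bigwedge V^*\otimes I_{\check\theta},\qquad K_\theta=\bigcap_m\ker i_m,\quad I_{\check\theta}=\bigcap_{\check m}\ker(\check m\wedge\cdot).$$
Let $\mathcal K$ on $V^*$ and $\mathcal I$ on $W$ be the sheaves with stalks $K_\theta$ and $I_{\check\theta}$. We obtain an exact sequence
$$0\to\mathcal K\boxtimes\mathcal I\to\big(\mathcal K\boxtimes\textstyle\bigwedge W^*\big)\oplus\big(\bigwedge V^*\boxtimes\mathcal I\big)\to\operatorname{gr}\mathcal F\to0 .$$

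Now $K_\theta$ is the exterior algebra on the rays of the simplicial normal cone of $\theta$. Thus $\mathcal K$ is the direct sum, over the cones of the normal fan of $\triangle$, of the constant sheaves on their open stars, extended by zero. So $H^\bullet_c(\mathcal K)$ lies in degree $a$. Contraction with a volume form gives $\mathcal I$ the same shape, so $H_c^\bullet(\mathcal I)$ lies in degree $b$. Therefore $H^q_c(\mathcal F)=0$ for $q\le n-2$, that is,
$$H^q(S,\mathcal F)=0\quad\text{for }1\le q\le n-3.\tag{2.1}$$

It remains to show that $H^{n-2}(S,\mathcal F)=0$ for $n\ge3$. By induction, the Verdier dual of $\mathcal F^p|_S$ is concentrated in one degree, where it is the sheaf $\mathcal Hom(\mathcal F^p,\mathbb R)$. This sheaf is $\mathcal F^{n-p}$, because a homomorphism to $\mathbb R$ is determined off $\Delta$ and every parallel $(n-p)$-form defines one. Hence $H^{n-2}(S,\mathcal F^p)$ is dual to $H^1(S,\mathcal F^{n-p})$, which vanishes for $n\ge4$ by (2.1).

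For $n=3$, the sheaf $\mathcal F^1|_S$ has rank 3, except at three points where it has rank 2. Its Euler characteristic is 3, and $h^0+h^2=b+a=3$. So $h^1=0$, as in [Ru, §2]. The sheaf $\mathcal F^2$ is dual to $\mathcal F^1$, and $\mathcal F^0,\mathcal F^3$ are constant. ∎

## 3. The cohomology of dual blocks

For a closed subset $Z$ of a Euclidean space, let $\mathcal A^\bullet$ be the sheaf of germs along $Z$ of smooth forms on the ambient space. For any sheaf $\mathcal G$ of real vector spaces on $Z$, the complex $\Gamma(Z,\mathcal G\otimes\mathcal A^\bullet)$ computes $H^\bullet(Z,\mathcal G)$ and is exact in $\mathcal G$. We embed $B$ by its barycentric coordinates.

Following [La], we write $d'h\in\mathcal F^1$ for the differential of an affine function and $d''$ for the de Rham differential. All elements of degree one anticommute. On an $n$-simplex with affine coordinates $x_i$ of unit density, we set
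$$\int g\prod_i d'x_i\,d''x_i=\int g\,dx .$$
Summing over the simplices defines the trace on $H^{n,n}$.

For simplices $t\subset r$, let $F_t(r)\subset F(r)$ consist of the forms killed by contraction with $V_t$. Let $u\subset t\subset r$. By Lemma 7, we can choose affine functions $h_w$ on $U_t$ with $h_w=\lambda_w$ on $t$. For $w\in t\setminus u$, the $d'h_w$ are dual to a basis of $V_t/V_u$, so
$$F_u(r)=\textstyle\bigwedge(d'h_w:w\in t\setminus u)\otimes F_t(r).\tag{3.1}$$

Fix $0<\epsilon<1/(n+1)$. The **dual block** $\check u$ of a simplex $u$ is the set of points $z=(\lambda_w)_{w\notin u}$ with $0\le\lambda_w\le\epsilon$ for which $r(z)=u\cup\{w:\lambda_w>0\}$ is a simplex. It is a ball of dimension $c=n-\dim u$. Put $t(z)=u\cup\{w:\lambda_w=\epsilon\}$. Let $\mathcal C_u$ be the sheaf of graded algebras on $\check u$ with stalks $F_{t(z)}(r(z))$, and define
$$A^{a,q}(u)=H^q(\check u,\mathcal C^a_u).$$
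For $t\supset u$, the block $\check t$ is a face of $\check u$ on which $\mathcal C_u$ restricts to $\mathcal C_t$. This gives restriction maps $A(u)\to A(t)$.

For an $n$-simplex $r$, let $\nu(r)$ be $n!$ times its volume. The sheaf $\mathcal C_u^c$ is the orientation sheaf of the interior of $\check u$, extended by zero. So integration gives an isomorphism $\deg_u\colon A^{c,c}(u)\to\mathbb R$. We normalize it so that the form $g\prod_{w\in r\setminus u}d'\lambda_w\,d''\lambda_w$ on the cube $[0,\epsilon]^{r\setminus u}$ contributes $\nu(r)^{-1}\int g\,d\lambda$.

Choose a smooth function $\varrho$ that equals $0$ near $(-\infty,0]$ and $1$ near $[\epsilon,\infty)$. The functions
$$\pi_t=\prod_{w\in t}\varrho(\lambda_w)\prod_{w\notin t}\big(1-\varrho(\lambda_w)\big)$$
form a partition of unity on $B$. They also form one on $\check u$, once the factors with $w\in u$ are omitted.

Let $f$ be piecewise linear on $U_u$. For $t\supset u$, choose $h_t$ affine on $U_t$ with $h_t=f$ on $t$. Then $\sum_td'h_t\,d''\pi_t$ is a closed section of $\mathcal C^1_u\otimes\mathcal A^1$. Indeed, $\sum d''\pi_t=0$, and the $h_t$ that occur near $z$ all agree on $t(z)$. The class of this form in $A^{1,1}(u)$, again denoted $f$, is independent of the choices. It is compatible with restriction and vanishes if $f$ is affine.

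We write $L$ for the class of $\Phi$ and $D_w$ for the class of $\lambda_w$. For a set $J$ of vertices, we put $D_J=\prod_{w\in J}D_w$.

**Proposition 10.** *Let $u$ be a simplex.*

1. *$A^{a,q}(u)=0$ for $q>a$, and $A^{a,a}(u)$ is spanned by the $D_{r\setminus u}$ with $r\supset u$ and $|r\setminus u|=a$. If $\dim r=n$, then $\deg_uD_{r\setminus u}=1/\nu(r)$.*
2. *For $t\supset u$ we have $\deg_u(\alpha D_{t\setminus u})=\deg_t(\alpha|_t)$. If $u\cup J$ is not a simplex, then $D_J=0$.*
3. *If $B$ is symple, then $A^{a,q}(u)=0$ for $q\ne a$, and the pairing $\deg_u(\alpha\beta)$ on $A(u)$ is perfect.*

*Proof.* (1) Filter $\check u$ by the dimension of the cubes $Z_r=[0,\epsilon]^{r\setminus u}$. On the stratum $(0,\epsilon]^{r\setminus u}$, formula (3.1) gives
$$\mathcal C_u=F_r(r)\otimes\mathop{\boxtimes}_{w\in r\setminus u}\big(\mathbb R_{(0,\epsilon]}\oplus\mathbb R_{(0,\epsilon)}\,d'h_w\big).$$
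A half-open interval has no compactly supported cohomology. So $A^{a,\bullet}(u)$ is the cohomology of a complex with $q$th term $\bigoplus_{|r\setminus u|=q}F^{a-q}_r(r)$. This term vanishes for $q>a$, and for $q=a$ each summand is $\mathbb R$.

For $w\notin u$, represent $D_w$ using $h_t=0$ whenever $w\notin t$. If $|r\setminus u|=a$, the form $D_{r\setminus u}$ then vanishes near all cubes of dimension at most $a$ other than $Z_r$. So it defines an element of the summand of $r$, which we compute by integration. On $Z_r$, with $d'$-forms restricted to $V_r$, we have
$$D_w=d'\lambda_w\,d''\varrho(\lambda_w)-d''\beta_w,\qquad\beta_w=\sum_{t\ni w}\pi_t\,d'(h_t-\lambda_w).$$
All these forms vanish near $\lambda_w=0$, and none involves $d'\lambda_{w'}$ near $\lambda_{w'}=\epsilon$. By Stokes' theorem, the $\beta_w$ do not contribute to the integral of the product over $Z_r$. The integral is therefore 1, which proves (1).

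(2) By the choice of $\varrho$, we can represent $D_{t\setminus u}$ by a form supported arbitrarily close to $\check t$. Hence $\alpha D_{t\setminus u}$ depends only on $\alpha|_t$. By (1) we may then take $\alpha=D_{r\setminus t}$ with $\dim r=n$, and both sides equal $1/\nu(r)$. The last claim is clear from the supports.

(3) Filter $\check u$ by the dimension of the faces $\check t$. The strata are the open cones $\check t^\circ=\{t(z)=t\}$. Near an interior point of $t$, the space $B$ is the product of $V_t$ and $\check t^\circ$, and $\mathcal F\cong\bigwedge V_t^*\otimes\mathcal C_t$ by (3.1). By Proposition 9, $H^\bullet_c(\check t^\circ,\mathcal C_t)$ lies in degree $\dim\check t$.

So $A^{a,\bullet}(u)$ is also the cohomology of a complex with $q$th term $\bigoplus_{\dim\check t=q}H_c^q(\check t^\circ,\mathcal C_t^a)$. This term vanishes for $q<a$, because then $\mathcal C^a_t=0$. Hence $A^{a,q}(u)=0$ for $q<a$, and
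$$A^{a,a}(u)\to\bigoplus_{\dim\check t=a}A^{a,a}(t)$$
is injective. By (2), this injectivity says that the pairing is nondegenerate. ∎

## 4. Hodge–Riemann relations for dual blocks

Let $A=A^0\oplus\dots\oplus A^c$ be an algebra with Poincaré duality. We say that $L\in A^1$ **polarizes** $A$ if, for all $a\le c/2$, the map $L^{c-2a}\colon A^a\to A^{c-a}$ is bijective and $(-1)^a\deg(\alpha^2L^{c-2a})$ is positive definite on the kernel of $L^{c-2a+1}$ in $A^a$.

Let $P$ be a simple polytope, not necessarily rational. Its algebra $A(P)$ has one generator $D_g$ for each outer facet normal $g$. The relations are $\sum_g\ell(g)D_g=0$ for linear functions $\ell$, and the vanishing of each monomial whose facets do not meet. This algebra has Poincaré duality. The algebra of a face is the quotient of $A(P)$ by the annihilator of the monomial of that face. We use the following known result.

**Theorem 11** ([McM, Ti]; [CKS, Lemma 1.16], in the form of [Ca, Theorem 3.2]). *Let $\zeta_1,\dots,\zeta_l\in A^1(P)$ be classes of convex piecewise linear functions on the normal fan of $P$, with nonzero product $\zeta$. Then the class of every strictly convex function polarizes $A(P)/\operatorname{ann}\zeta$, with the degree map $\alpha\mapsto\deg(\alpha\zeta)$.*

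The case $l=0$ is McMullen's theorem. The general case follows by applying the descent lemma of [CKS] $l$ times.

**Proposition 12.** *If $B$ is polarized and symple, then $L$ polarizes $A(u)$ for every simplex $u$.*

*Proof.* Fix a vertex $b_\tau$ of $u$ and use the notation of (1.1).

*Step 1: a polytope.* In $V\oplus\mathbb R^l\oplus W$, with coordinates $(x,z,y)$ and standard basis $e_j$ of $\mathbb R^l$, consider the vectors
$$g_w=\Big(x(w),\,-\sum_j\psi_j(y(w))e_j,\,y(w)\Big),\qquad g_{j,m}=(m,e_j,0),\qquad g_{j,\infty}=(0,-e_j,0).$$
Here $w$ runs over the link of $b_\tau$, and $m$ runs over the vertices of $\triangle_j$. Let $P$ be the subset of the dual space defined by
$$g_w\le\Phi_\tau(w),\qquad g_{j,m}\le0,\qquad g_{j,\infty}\le C\delta_\tau ,$$
with $C$ a large constant. We determine which inequalities can be tight simultaneously at a point $(\xi,\gamma,\eta)\in P$.

The inequalities for $w=b_\omega$ with $\omega\subsetneq\tau$ say that $\xi$ is a subgradient of $\chi|_\tau$ at $b_\tau$. So $\xi=O(\delta_\tau)$. By Lemma 8(1), the tight ones form a chain, and every chain occurs. Let $\omega$ be the smallest member of this chain, with $\omega=\tau$ if the chain is empty.

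The inequalities indexed by $j$ read $-C\delta_\tau\le\gamma_j\le-\max\xi(\triangle_j)$. For large $C$, this interval has positive length. So $(j,\infty)$ and $(j,m)$ are never both tight. By Lemma 8(3), $(j,m)$ can be tight only if $m\in\triangle_j(\omega)$.

For fixed $\xi$ and $\gamma$, the inequalities for $w=b_\sigma$ with $\sigma\supsetneq\tau$ read $\eta(y(b_\sigma))\le\Phi_\tau(b_\sigma)+O(\delta_\tau)$. By Lemma 8(2), the tight ones form a chain, and every chain occurs.

The tight vectors are linearly independent. To see this, consider a relation among them.

- Projecting to $W$ removes the $g_{b_\sigma}$.
- Projecting to $\mathbb R^l$ removes the $g_{j,\infty}$. It also shows that, for each $j$, the coefficients of the $g_{j,m}$ sum to zero, so their combination is tangent to $\triangle_j(\omega)$.
- Working modulo the tangent space of $\omega$ now removes the remaining $g_w$.
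- Finally, the $g_{j,m}$ are independent, because the $\triangle_j$ are simplices with independent tangent spaces.

So $P$ is a simple polytope. We denote the generators of $A(P)$ by $D_w$, $D_{j,m}$ and $D_{j,\infty}$.

*Step 2: the classes $\zeta_j$.* The function $z_j+\psi_j(y)$ is convex and is linear on the cones of the normal fan. It equals $1$ on $g_{j,m}$, equals $-1$ on $g_{j,\infty}$, and vanishes on the other generators. It does not change sign on any cone. So $\max(0,z_j+\psi_j(y))$ is convex and linear on the cones, and its class is
$$\zeta_j=\sum_mD_{j,m}=D_{j,\infty}+[\psi_j\circ y].\tag{4.1}$$
Put $\zeta=\prod\zeta_j$ and $\bar A=A(P)/\operatorname{ann}\zeta$. In $\bar A$ we have $D_{j,\infty}=0$. Since the $g_{j,m}$ are independent, the linear relations express each $D_{j,m}$ through the $D_w$. Thus the $D_w$ generate $\bar A$.

*Step 3: relations in $\bar A$.* Let $r\ni b_\tau$ be a simplex, with smallest cell $\omega$ and largest cell $\sigma$. Let $f$ be affine on $U_r$ with $f(b_\tau)=0$. We claim that
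$$D_{r\setminus b_\tau}\sum_wf(w)D_w=0\quad\text{in }\bar A.\tag{4.2}$$

For each vertex $v$ of $\omega$, we have $f=\xi\circ x_v+\eta_v\circ y$ on $U_r$, with $\xi\in V^*$ independent of $v$. Comparing two vertices $v,v'$ shows that $\sum_j\xi(m_j(v')-m_j(v))\psi_j$ is linear on the star of the cone of $\sigma$. The $\psi_j$ depend on independent variables. So for each $j$, either $\xi$ is constant on $\triangle_j(\omega)$ or $\psi_j$ is linear on that star.

Fix $v\in\omega$. By (1.1), the linear function $\xi\big(x-\sum z_jm_j(v)\big)+\eta_v(y)$ takes the value $f(w)$ on $g_w$ for all $w$ in the closed star of $r$. So the left side of (4.2) equals
$$-\sum_{j,m}\xi\big(m-m_j(v)\big)\,D_{r\setminus b_\tau}D_{j,m}.$$
Every term vanishes, for one of three reasons.

- If $m\notin\triangle_j(\omega)$, the monomial is zero by Step 1.
- If $m\in\triangle_j(\omega)$ and $\xi$ is constant on $\triangle_j(\omega)$, the coefficient is zero.
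- If $\psi_j$ is linear on the star, then $D_{r\setminus b_\tau}[\psi_j\circ y]=0$. By (4.1), $\zeta_jD_{r\setminus b_\tau}D_{j,m}=D_{j,\infty}D_{r\setminus b_\tau}D_{j,m}=0$.

*Step 4: comparison.* The algebras $\bar A$ and $A(b_\tau)$ both have Poincaré duality in degree $n$ and are generated by the $D_w$. In both, monomials not supported on a simplex vanish and (4.2) holds. For $A(b_\tau)$ this is Proposition 10.

These relations determine the degree map up to a scalar. Indeed, by Lemma 7 they reduce every monomial to squarefree ones. An affine function vanishing on an $(n-1)$-simplex then relates the monomials of the two adjacent $n$-simplices, and the link of $b_\tau$ is a sphere.

The scalar is positive. If $r$ is an $n$-simplex with smallest cell $v$, then $D_{r\setminus b_\tau}\zeta=D_{r\setminus b_\tau}\prod_jD_{j,m_j(v)}$ is the monomial of a vertex of $P$. Hence $A(b_\tau)\cong\bar A$, and $L$ is the image of the class of the support function of $P$.

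By Proposition 10,
$$A(u)=A(b_\tau)/\operatorname{ann}D_{u\setminus b_\tau}=A(P')/\operatorname{ann}\zeta ,$$
where $P'$ is the face of $P$ with monomial $D_{u\setminus b_\tau}$. Now apply Theorem 11 to $P'$. ∎

## 5. The weight filtration and the proof of the main theorem

In this section $B$ is polarized and symple. For $z\in B$, put
$$s(z)=\{w:\lambda_w>\epsilon\},\qquad t(z)=\{w:\lambda_w\ge\epsilon\},\qquad r(z)=\{w:\lambda_w>0\}.$$
These are nonempty simplices. The **handles** $H_u=\{z:s(z)\subset u\subset t(z)\}$ cover $B$ and have disjoint interiors. We identify $H_u$ with $u\times\check u$, where the first component has barycentric coordinates proportional to $(\lambda_w-\epsilon)_{w\in u}$. This component is interior to the face $s(z)$, while $t(z)$ and $r(z)$ agree with their definitions in §3.

Let $u\subset r$ and $0\ne\alpha\in F(r)$. Let $b$ be maximal such that the contraction of $\alpha$ with some $b$ vectors of $V_u$ is nonzero. We put $\operatorname{wt}_u\alpha=2b-\dim u$. By (3.1), $\alpha$ has a well-defined leading term in $\bigwedge^bV_u^*\otimes F_u(r)$. Define an increasing filtration of $\mathcal F$ by the subsheaves with stalks
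$$(M_k)_z=\{\alpha\in F(r(z)):\operatorname{wt}_u\alpha\le k\text{ whenever }z\in H_u\}.$$

Let $\mathcal V$ be the sheaf on the simplex $u$ whose stalk on the interior of a face $s$ is $V_s$. Put $d=\dim u$ and $\Omega_u=d'\lambda_1\cdots d'\lambda_d$, where the vertices of $u$ are numbered $0,\dots,d$. Let $\mathcal S_u^b\subset\bigwedge^bV_u^*$ be the image of $\bigwedge^{d-b}\mathcal V$ under contraction into $\Omega_u$. Its stalk on the interior of $s$ consists of the forms divisible by $\prod_{w\in u\setminus s}d'\lambda_w$.

**Lemma 13.** *Taking leading terms gives an isomorphism*
$$M_k/M_{k-1}\cong\bigoplus_{2b-\dim u=k}\mathcal S^b_u\boxtimes\mathcal C_u ,$$
*where each summand is a sheaf on the closed set $H_u$.*

*Proof.* Work at a point with simplices $s\subset t\subset r$, and fix $w_0\in s$. By (3.1), $F(r)$ is the direct sum of the spaces $\prod_{w\in J}d'h_w\cdot F_t(r)$ for $J\subset t\setminus w_0$. This decomposition splits the filtrations by $\operatorname{wt}_u$ for all $u$ with $s\subset u\subset t$. On the summand of $J$,
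$$\operatorname{wt}_u=|J\cap u|-|u\setminus(J\cup w_0)| .$$
This is maximal exactly for $u=s\cup J$. So the summand of $J$ contributes to this $u$ only. The sets $J$ that contribute to a given $u$ are those with $u\setminus s\subset J\subset u\setminus w_0$. Their summands make up the stalk of $\mathcal S_u^\bullet\boxtimes\mathcal C_u$. ∎

Choose a smooth partition of unity $\mu_w$ near $B$ with $\operatorname{supp}\mu_w\subset\{\lambda_w>\epsilon\}$. On $\Gamma(B,\mathcal F\otimes\mathcal A)$, the operators of the introduction are given by
$$L=\sum_td''\pi_t\,d'\Phi_t,\qquad N=\sum_wd''\mu_w\;i_{w-w_0},$$
where near $z$ the vertex $w_0$ is any element of $s(z)$. The first is multiplication by a closed even form, and the second is an even derivation commuting with $d''$.

At $z$, the $d'$-part of $L$ is killed by $V_{t(z)}$, while $N$ contracts only with vectors in $V_{s(z)}$. Hence $L$ and $N$ commute, $L$ preserves $M_k$, and $N$ maps $M_k$ to $M_{k-2}$. On the summand of $u$ in Lemma 13, $L$ acts by the class $L\in A^{1,1}(u)$. The operator $N$ acts by a class in $H^1(H_u,\mathcal V)=H^1(u,\mathcal V)$.

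**Lemma 14.** *For $0\le j\le d$, the cohomology of $\mathcal S_u^{d-j}$ lies in degree $j$ and has basis $N^j\Omega_u$. If we integrate in the coordinates $\lambda_1,\dots,\lambda_d$, then*
$$\int_u\Omega_u\,N^d\Omega_u=(-1)^{d(d-1)/2}.$$

*Proof.* The sequences $0\to\bigwedge^jV_s\to\bigwedge^j\mathbb R^s\to\bigwedge^{j-1}V_s\to0$ form an exact sequence of sheaves on $u$. The middle sheaf is a sum of constant sheaves on the open stars of the faces with $j$ vertices, extended by zero. For $1\le j\le d$ it is acyclic. By induction, the cohomology of $\bigwedge^j\mathcal V$ is one-dimensional and lies in degree $j$.

We have $N^d\Omega_u=d!\,d''\mu_1\cdots d''\mu_d$. The map $\mu\colon u\to u$ preserves every face, so it has degree one. Reordering the factors gives the integral. In particular, all $N^j\Omega_u$ are nonzero. ∎

*Proof of Theorem 1.* By Lemmas 13 and 14 and Proposition 10(3),
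$$E:=\bigoplus_kH^\bullet(B,M_k/M_{k-1})=\bigoplus_u\ \bigoplus_{j=0}^{\dim u}N^j\Omega_u\otimes A(u).\tag{5.1}$$
An element of $N^j\Omega_u\otimes A^{a,a}(u)$ has $p=d-j+a$, $q=j+a$ and weight $k=d-2j$. So the part $E^{p,q}$ of bidegree $(p,q)$ lies entirely in weight $p-q$.

It follows that the spectral sequence of $M$ has only one nonzero differential $d_1\colon E^{p,q}\to E^{p,q+1}$, and that $H^{p,q}$ has only one nonzero graded piece. Thus
$$H^{p,q}=H^q(E^{p,\bullet},d_1).\tag{5.2}$$
Concretely, an element of $E^{p,q}$ is represented by a form $\alpha$ in $M_{p-q}$ with $d''\alpha$ in $M_{p-q-1}$, and $d_1\alpha$ is the class of $d''\alpha$. The operators $L$ and $N$ commute with $d_1$ and are compatible with (5.2).

Let $\alpha$ and $\beta$ be forms in $M_k$ and $M_{k'}$. A nonzero element of $\mathcal F^n$ has $\operatorname{wt}_u=\dim u$. Looking at the interiors of the handles, we see that $\int\alpha\beta=0$ if $k+k'<0$. If $k+k'=0$, the integral depends only on the leading terms. So it induces a pairing on $E$, which is compatible with (5.2).

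For this pairing, the summands of distinct $u$ in (5.1) are orthogonal. By Fubini's theorem and the normalization of $\deg_u$, the pairing on the summand of $u$ is the product of the pairings given by $\int_u$ and $\deg_u$.

For $\alpha$ of total degree $e=p+q$, put
$$Q(\alpha,\beta)=(-1)^{e(e-1)/2}\int\alpha\beta .$$
Then $L$, $N$ and $d_1$ are all skew for $Q$. For $L$ this follows from the sign. For $N$ it holds because $N$ is a derivation and $\mathcal F^{n+1}=0$. For $d_1$ it follows from Stokes' theorem and the sign.

By (5.1) and Proposition 12, $E$ is a representation of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ with raising operators $L$ and $N$, in which $E^{p,q}$ has weight $(p+q-n,\,q-p)$. The lowest weight vectors in $E^{p,q}$ are the sums $\alpha=\sum\Omega_u\otimes\alpha_u$ over simplices of dimension $d=p-q$, with each $\alpha_u\in A^{q,q}(u)$ primitive. Since $e=d+2q$, we have $e(e-1)/2\equiv d(d-1)/2+q$ modulo 2. Lemma 14 therefore gives
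$$Q(\alpha,L^{n-p-q}N^{p-q}\beta)=\sum_u(-1)^q\deg_u\big(\alpha_u\beta_uL^{n-d-2q}\big)$$
for two such vectors. This form is symmetric, and it is positive definite by Proposition 12.

By Lemma 16 in the appendix, the cohomology of $d_1$ is identified, compatibly with $L$, $N$ and $Q$, with a subrepresentation of $E$ on which $Q$ is nondegenerate. All three assertions follow. ∎

*Proof of Corollary 2.* Part (1) is immediate from the action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$.

For (2), decompose the cohomology orthogonally into irreducible representations. Take one whose lowest weight vector $\alpha$ lies in $H^{p,q}$, and put $a=n-p-q$ and $b=p-q$. If $a$ and $b$ are odd, it contributes zero to both sides. If they are even, it contributes $(-1)^q$ to the alternating sum. It meets $H^{n/2,n/2}$ in the line spanned by $L^{a/2}N^{b/2}\alpha$, whose square has sign $(-1)^q$.

Part (3) follows from Theorem 1(1), because Ruddat's pairing agrees with the cup product [Ru, §4]. ∎

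## 6. Proofs for the theorems on parallel forms

In this section $B$ is polarized and positive, but not necessarily symple. Parts (1) and (2) of Proposition 10 still apply. By Lemma 8(4), in $A(u)$ we have
$$L=\sum_w\Phi_u(w)D_w,$$
where $w$ runs over the link of $u$ and all coefficients are positive. By induction on $c=n-\dim u$, it follows that $\deg_uL^c>0$.

**Proposition 15.** *Let $c\ge2$, and let $f$ be piecewise linear on $U_u$ with $\deg_u(fL^{c-1})=0$. Then $\deg_u(f^2L^{c-2})\le0$, with equality only if $f$ is affine.*

*Proof.* By Lemma 7, we may restrict to functions that vanish on $u$.

Let $c=2$. It suffices to show that the form $\deg_u(f^2)$ has at most one positive eigenvalue. The inequality then follows from $\deg_uL^2>0$. In the case of equality, $f$ lies in the radical, so $\deg_{uw}f=0$ for all $w$. This says that $f$ does not bend.

If $u\not\subset\Delta$, then $U_u$ lies in one chart. The form is then the mixed area of polygons, and the claim is Minkowski's inequality.

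If $u\subset\Delta$, the chain $u$ begins with an edge $[v,v']$ and ends with the common facet of two maximal cells $\sigma,\sigma'$. Its link is the cycle $v,b_\sigma,v',b_{\sigma'}$. Let $f$ be the function that is linear in the chart $\phi_v$, vanishes on $u$ and at $b_\sigma$, and has $f(v')=1$. It does not bend along $uv$, $ub_\sigma$ or $ub_{\sigma'}$. By positivity, there is $\kappa\ge0$ such that $f+\kappa\lambda_{b_{\sigma'}}$ is linear in $\phi_{v'}$. Hence
$$\deg_u(f^2)=\deg_u(fD_{v'})=-\kappa\deg_u(D_{b_{\sigma'}}D_{v'})\le0,\qquad \deg_u(fD_{b_\sigma})=0 .$$
There is also a nonzero affine function $h$ vanishing on the common facet. It makes $D_{b_\sigma}$ a multiple of $D_{b_{\sigma'}}$, so $D_{b_\sigma}^2=0$. The form is thus negative semidefinite on the span of $h$, $\lambda_{b_\sigma}$ and $f$, which has codimension one.

Now let $c\ge3$. Put $\gamma_w=\deg_{uw}(L^{c-1})/\Phi_u(w)>0$. On functions on the link, define
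$$\langle f,g\rangle=\sum_w\gamma_wf(w)g(w),\qquad (Tf)(w)=\gamma_w^{-1}\deg_{uw}(fL^{c-2}).$$
Then $\langle f,Tg\rangle=\deg_u(fgL^{c-2})$ and $T\Phi_u=\Phi_u$. The induction hypothesis gives
$$\deg_{uw}(fL^{c-2})^2\ge\deg_{uw}(f^2L^{c-3})\,\deg_{uw}(L^{c-1}).$$
Dividing by $\gamma_w$ and summing yields $\langle Tf,Tf\rangle\ge\langle f,Tf\rangle$. So $T$ has no eigenvalue in $(0,1)$.

The off-diagonal entries of $T$ are nonnegative, and they are positive on the edges of the link, which is connected. By the Perron–Frobenius theorem, $1$ is the largest eigenvalue and it is simple. So $T$ is negative semidefinite on the orthogonal complement of $\Phi_u$, which is the asserted inequality.

In the case of equality, $Tf=0$. Then $f$ satisfies the hypothesis of the proposition for every $uw$, and $\sum_w\Phi_u(w)\deg_{uw}(f^2L^{c-3})=0$. By induction, $f$ is affine on every $U_{uw}$, hence on $U_u$. ∎

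*Proof of Theorem 3.* Let $1\le q\le n$. Give the alternating $q$-cochains of $\mathscr T$ the norm
$$\|f\|^2=\sum_tf(t)^2\deg_t(L^{n-q}).$$
Every cohomology class contains a unique *harmonic* cocycle, meaning one orthogonal to the coboundaries. For a cocycle $f$ and an oriented $(q-1)$-simplex $u$, put
$$g_u=\sum_wf(w,u)\lambda_w .$$
Then $f$ is harmonic if and only if $\deg_u(g_uL^{n-q})=0$ for all $u$.

We claim that $f$ is harmonic if and only if every $g_u$ is affine on $U_u$. One direction is clear, and so is the other when $q=n$. Let $q<n$ and let $f$ be harmonic. For vertices $w_0,\dots,w_{q+1}$, with repetitions allowed, put
$$[w_0,\dots,w_{q+1}]=\deg_{w_0}\big(D_{w_1}\cdots D_{w_{q+1}}L^{n-q-1}\big).$$
By Proposition 10(2), this symbol is symmetric and vanishes unless the vertices span a simplex. Its sum over any one entry is zero, because $\sum\lambda_w=1$ is affine. Since $f$ is a cocycle,
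$$0=\sum_{w_0,\dots,w_{q+1}}\Big(\sum_i(-1)^if(w_0,\dots,\widehat{w_i},\dots,w_{q+1})\Big)^2[w_0,\dots,w_{q+1}].$$
Expand the square. The $i$th diagonal term vanishes on summing over $w_i$. The mixed terms all contribute equally, by symmetry. What remains is
$$0=-(q+2)!\sum_u\deg_u\big(g_u^2L^{n-q-1}\big).$$
By Proposition 15, each summand is nonpositive. So each is zero, and every $g_u$ is affine.

A cocycle $f$ determines on each $n$-simplex $r$ a constant $q$-form $\alpha_r$, by
$$f(w_0,\dots,w_q)=\alpha_r(w_1-w_0,\dots,w_q-w_0).$$
On $r\supset u$, the differential of $g_u$ is, up to sign, the contraction of $\alpha_r$ with the $(q-1)$-vector of $u$. Let $r$ and $r'$ share a facet $t$. The $(q-1)$-vectors of the faces of $t$ span $\bigwedge^{q-1}V_t$, and a $q$-form killed by all of them is zero. Hence the $g_u$ with $u\subset t$ have no bend along $t$ if and only if $\alpha_r=\alpha_{r'}$ in a chart across $t$.

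So the harmonic cocycles correspond exactly to the parallel forms. Parallel forms are piecewise polynomial forms, so integration is multiplicative on cohomology. ∎

*Proof of Theorem 4.* Suppose first that $B$ is orientable, and let $Y$ be a parallel subbundle of the tangent bundle whose determinant has trivial holonomy. Contracting a parallel section of $\det Y$ into the volume form gives a nonzero parallel form $\beta$. By Theorem 3 and Poincaré duality on the manifold $B$, there is a parallel form $\eta$ of degree $\operatorname{rk}Y$ with $\eta\wedge\beta\neq0$. This means that $\eta|_Y\ne0$. The kernel of $m\mapsto(i_m\eta)|_Y$ is then a parallel complement of $Y$.

The monodromy of a meridian of $\Delta$ is a transvection or the identity, so it acts trivially on any $\det Y$. In (1), let $Y$ be rational. Then $\det Y$ has holonomy in $\{\pm1\}$, and the preceding argument applies on a finite cover of $B$. Averaging the resulting projection gives a complement on $B$. So the representation is semisimple over $\mathbb Q$, hence over $\mathbb R$.

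In (2), the holonomy group is generated by transvections, so every $\det Y$ is trivial. The representation is therefore a sum of irreducibles $\Lambda_i$. None is trivial, since $H^1(B,\mathbb R)=0$ excludes parallel 1-forms. A transvection acts nontrivially on only one summand, so the holonomy group is a product of irreducible groups generated by transvections.

The Zariski closure contains the full one-parameter group of each of these transvections. By McLaughlin's theorem [McL], an irreducible subgroup of $\mathrm{SL}(\Lambda_i)$ generated by such groups is $\mathrm{SL}(\Lambda_i)$ or $\mathrm{Sp}(\Lambda_i)$. The invariant forms of these groups are generated by the volume form and by the symplectic form respectively. Theorem 3 now gives the cohomology ring. ∎

## Appendix A. Polarized bigraded Lefschetz modules

The following lemma is due to Saito [Sa] and Guillén–Navarro Aznar [GN]. We include the proof to fix the signs.

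**Lemma 16.** *Let $E$ be a finite-dimensional real representation of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ with raising operators $L,N$ and an invariant bilinear form $Q$. Assume that $Q(\cdot,L^aN^b\,\cdot)$ is symmetric and positive definite on the lowest weight vectors of weight $(-a,-b)$, for all $a,b$. Let $d_1$ be a $Q$-skew operator of weight $(1,1)$ that commutes with $L$ and $N$ and satisfies $d_1^2=0$. Then $\ker d_1$ contains a subrepresentation on which $Q$ is nondegenerate and which maps isomorphically onto the cohomology of $d_1$.*

*Proof.* Let $S\in\mathrm{SL}_2\times\mathrm{SL}_2$ be the Weyl element. For a lowest weight vector $\alpha$ of weight $(-a,-b)$, it sends $L^iN^j\alpha$ to a positive multiple of $(-1)^{i+j}L^{a-i}N^{b-j}\alpha$. So $Q(\cdot,S\,\cdot)$ is a scalar product. The adjoint of $d_1$ for this product is $d_1^*=-S^{-1}d_1S$.

We may assume $d_1\neq0$. Then $d_1$ is a highest weight vector of a four-dimensional subrepresentation $R\subset\operatorname{End}E$, which contains $d_1^*$. The representation $\operatorname{Sym}^2R$ is the sum of a trivial one and the irreducible one generated by the square of $d_1$. The anticommutator $\operatorname{Sym}^2R\to\operatorname{End}E$ kills the latter, because $d_1^2=0$.

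Hence $d_1d_1^*+d_1^*d_1$ is invariant. Its kernel is a subrepresentation that maps isomorphically onto the cohomology. It is stable under $S$, so $Q$ is nondegenerate on it. ∎
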